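\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\Prob{\mathbb{P}}
\def\EXP{\mathbb{E}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\bQ{\mathbf{Q}}
\def\bD{\mathbf{D}}
\def\rP{\mathrm{P}}
\def\rE{\mathrm{E}}
\def\hP{\hat{\mathrm{P}}}
\def\hE{\hat{\mathrm{E}}}
\def\ZZ{\mathbb{Z}}
\def\LL{\mathbb{L}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cT{\mathcal{T}}
\def\Cov{\mathrm{Cov}}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Local Limit Theorems for Ballistic RWRE]
{Local Limit Theorems for Ballistic Random Walks in a Random Environment in Dimension Two and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
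We consider random walks in an i.i.d. uniformly elliptic random environment (RWRE) on $\ZZ^d$, $d\ge2$, under Sznitman's ballisticity condition (T). We prove the pointwise quenched Local Limit Theorem (LLT): for a.e. environment, the probability to be at $x$ at time $n$ equals the Gaussian kernel times a stationary random factor, with an error $O(n^{-d/2-\beta+\eps})$ which is uniform in $x$. Here $\beta=1/4$ if $d=2$ and $\beta=1/2$ if $d\ge3$, and both exponents are optimal. The earlier theorem of Berger, Cohen and Rosenthal gives convergence in $\ell^1$, without a rate, for $d\ge4$. We then obtain two corollaries with rate $n^{-\beta+\eps}$: a quenched Berry--Esseen bound, and the convergence, for a.e. environment, of the law of the environment viewed from the particle (EVFP).
\end{abstract}

\maketitle

\section{Introduction.}

Our subject is the probability that a random walk in a frozen random environment occupies a given site at a given time. For transient walks in dimension one, the annealed limit laws were found in \cite{KKS} and the quenched CLT in \cite{G,P}. Dolgopyat and Goldsheid proved the quenched LLT in the diffusive regime, first on $\ZZ$ \cite{DG1} and then on a strip \cite{DG2}. In their theorem the Gaussian kernel is multiplied by the invariant density of the EVFP process. They deduced that the law of this process converges for a.e. environment, which for nearest neighbour walks on $\ZZ$ is due to Lalley \cite{L}. Their proofs use products of random matrices and require a layer to have finitely many sites.

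On $\ZZ^d$, $d\ge2$, the theory of ballistic walks rests on the regeneration times of \cite{SZ} and on Sznitman's condition (T) \cite{Sz1,Sz2}. This condition gives a nonzero velocity, the annealed CLT, and the quenched CLT \cite{BZ,RS}. Local results are harder, because the invariant density has no explicit form. Bolthausen and Sznitman \cite{BS} constructed it for certain weakly disordered walks with $d\ge4$. Berger, Cohen and Rosenthal \cite{BCR} constructed it under (T) for $d\ge4$ and proved an LLT in which the error, summed over all sites, tends to zero. They conjectured the same for $d=3$, and expected that there is no invariant density for $d=2$. Peretz \cite{Pe} showed that the density exists in both of these dimensions. Convergence in $\ell^1$ does not give the asymptotics at any individual site, and we are not aware of a pointwise quenched LLT under (T) in any dimension $d\ge2$.

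We prove such a theorem for all $d\ge2$ and for arbitrary strength of disorder (Theorem \ref{ThQLLT}), and we find the optimal exponent of the error (Theorem \ref{ThOpt}). As a consequence, Lalley's theorem holds on $\ZZ^d$ with a polynomial rate, jointly with a quenched Berry--Esseen bound (Theorem \ref{ThEnv}).

The paper is organized as follows. Section \ref{ScModel} describes the model and the results, and Section \ref{ScPrel} collects the annealed estimates. As in \cite{DG1,DG2}, the central result is an LLT for the hitting of a distant layer. Its proof has three parts. In Section \ref{ScUpper} we bound the hitting probabilities from above. The point is that, once two walks are known to meet rarely, the largest mass of a cell of one small size satisfies a closed inequality, so that no induction on scales is needed. In Section \ref{ScMemory} we use entropy to show that the walk forgets its starting point at some polynomial rate. In Section \ref{ScHit} a second closed inequality turns this unspecified rate into the optimal one. Sections \ref{ScPos}--\ref{ScOpt} treat the walker's position, the EVFP process, and the lower bounds.

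Several tools are borrowed. The martingale which exposes the environment site by site, and its relation to the intersections of two walks, come from \cite{BS,RS,Be}. Estimating the mass of a cell by looking at a later layer is a device of \cite{Be,BCR}. Joint regeneration levels are used in \cite{RS}. The entropy inequality is that of \cite{BDKY}, although we have to apply it without a stationary measure.

We do not discuss time dependent environments. For these, see the $\ell^1$ LLT on the oriented percolation cluster in \cite{BBDS}, the LLT for balanced walks in \cite{DeG}, and \cite{BRS}, where the exponent $1/4$ appears in the fluctuations of the quenched mean.

\section{RWRE on $\ZZ^d$: the model and the results.}\label{ScModel}

\subsection{Definition of the model.}
Fix $d\ge2$ and $\kappa>0$. An environment is a family $\omega=(\omega_x)_{x\in\ZZ^d}$ of probability vectors on $\{\pm e_1,\dots,\pm e_d\}$ with $\omega_x(e)\ge\kappa$. Let $\Omega$ be the compact space of environments and let $(\cT^x\omega)_y=\omega_{x+y}$. The quenched law $\Prob_{\omega,y}$ of the walk started at $y$ is given by
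$$\Prob_{\omega,y}(X_{n+1}=x+e\,|\,X_n=x)=\omega_x(e).$$
The law of $\omega$ is $\bP$, and $\rP$ is the joint (annealed) law of $\omega$ and the walk started at $0$. The expectations are $\EXP_{\omega,y}$, $\bE$ and $\rE$. We omit $y$ if $y=0$, and we write $\|\cdot\|_q$ for the norm in $L^q(\bP)$.

Throughout the paper \emph{the vectors $\omega_x$ are i.i.d. and condition {\rm(T)} holds}. The latter means that for all $\ell$ in some nonempty open set of unit vectors and all $b>0$,
$$\limsup_{R\to\infty}R^{-1}\ln\rP\big(X_n\cdot\ell\text{ enters }(-\infty,-bR]\text{ before }[R,\infty)\big)<0 .$$
By \cite{BDR,GR}, a sufficiently fast polynomial decay is equivalent to this.

\subsection{Preparatory statements.}
Under (T), $X_n/n$ converges a.s. to a deterministic $v\ne0$, and (T) holds around every direction $\ell$ with $\ell\cdot v>0$ \cite{Sz1}. We choose the coordinates so that $v_1>0$. The set $L_k=\{x:x_1=k\}$ is called \emph{layer} $k$. Let $T_k$ be its hitting time and let $\cF_k=\sigma(\omega_x:x_1\le k)$.

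A time $n\ge1$ is a \emph{regeneration time} if $X_i\cdot e_1<X_n\cdot e_1\le X_j\cdot e_1$ whenever $i<n\le j$. Denote these times by $\tau_1<\tau_2<\dots$ and put $\tau_0=0$.

\begin{theorem}[\cite{SZ,Sz1,Sz2}]\label{ThReg}
(a) The event $\{X_n\cdot e_1\ge0\ \forall n\}$ has positive probability. Let $\hP$ be $\rP$ conditioned on it. Under $\rP$ all $\tau_j$ are finite, and the path $(X_{\tau_1+n}-X_{\tau_1})_{n\ge0}$ has law $\hP$ and is independent of $\cF_0\vee\sigma(\tau_1,X_{\cdot\wedge\tau_1})$. Under $\hP$ the translated pieces of the path between $\tau_j$ and $\tau_{j+1}$, $j\ge0$, are i.i.d., and $v=\hE X_{\tau_1}/\hE\tau_1$.

(b) $\tau_1$ has moments of all orders, and $\max_{n\le\tau_1}|X_n|$ has a finite exponential moment.
\end{theorem}

Let $\bD$ be the $\hP$-covariance matrix of $X_{\tau_1}-v\tau_1$ divided by $\hE\tau_1$. It is nondegenerate. Write $\varphi_\Gamma$ for the centered Gaussian density with covariance $\Gamma$, and set
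$$g(t,x)=2\varphi_{t\bD}(x-tv)\ \text{ for }t>0,\qquad g(t,x)=0\ \text{ for }t\le0 .$$
The factor $2$ accounts for parity: $(n,X_n)$ belongs to the lattice
$$\LL=\{(t,x)\in\ZZ\times\ZZ^d:\ t+x_1+\dots+x_d\text{ is even}\}.$$
Put $\LL_k=\{(t,x)\in\LL:x_1=k\}$ and
$$\beta=\tfrac14\ \text{ if }d=2,\qquad\beta=\tfrac12\ \text{ if }d\ge3 .$$

\subsection{Local limit theorems.}
We start with the time and the place at which a layer is first reached.

\begin{theorem}\label{ThHit}
There is a function $\pi\ge0$ on $\Omega$, with moments of all orders, such that for all $q<\infty$, $\eps>0$ and $k\ge1$
$$\sup_{(t,x)\in\LL_k}\big\|\Prob_\omega(T_k=t,\,X_t=x)-v_1\pi(\cT^x\omega)g(t,x)\big\|_q\le C_{q,\eps}\,k^{-d/2-\beta+\eps}.$$
\end{theorem}

The next theorem is our main result.

\begin{theorem}[Quenched LLT]\label{ThQLLT}
There is an a.s. positive function $\rho$ on $\Omega$, with $\bE\rho=1$ and with moments of all orders, for which the following holds. For all $\eps,B>0$ there is a random variable $\mathcal C(\omega)$, with moments of all orders, such that for a.e. $\omega$ and all $(n,x)\in\LL$ with $n\ge1$
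\begin{equation}\label{EqLLT}
\big|\Prob_\omega(X_n=x)-\rho(\cT^x\omega)g(n,x)\big|\le\frac{\mathcal C(\omega)}{n^{d/2+\beta-\eps}}\Big(1+\frac{|x-nv|}{\sqrt n}\Big)^{-B}.
\end{equation}
The same is true with $\rP(X_n=x)$ in place of $g(n,x)$.
\end{theorem}

Thus $\Prob_\omega(X_n=x)/g(n,x)=\rho(\cT^x\omega)+O(n^{-\beta+\eps})$ uniformly in $|x-nv|\le R\sqrt n$. We keep the error additive, since we do not prove a uniform lower bound on $\rho$. Summation of \eqref{EqLLT} over $x$ gives \cite[Theorem 1.11]{BCR} for every $d\ge2$, with the rate $n^{-\beta+\eps}$.

The exponent $\beta$ in Theorem \ref{ThQLLT} cannot be increased in any dimension. For $(n,x)\in\LL$ denote
$$R_n(x)=\Prob_\omega(X_n=x)-\rho(\cT^x\omega)g(n,x).$$

\begin{theorem}\label{ThOpt}
(a) If the local drift $\sum_e\omega_0(e)e$ is not a.s. constant, then
$$\limsup_{n\to\infty}n^{(d+1)/2}\sup_x\|R_n(x)\|_1>0 .$$

(b) Let $d=2$. Suppose that $\omega_0(\pm e_1)=a_\pm$ are constants with $a_+>a_-$, and that $\omega_0(e_2)$ is not a.s. constant. Then for each $\eps>0$ and all large $n$ we have $\sup_x\|R_n(x)\|_2\ge n^{-5/4-\eps}$.
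\end{theorem}

The walks in (b) satisfy (T), because their drift in direction $e_1$ is uniformly positive.

\subsection{Environment seen by the particle.}
Let $d\bQ=\rho\,d\bP$, and let $\mathfrak N$ be the centered Gaussian law with covariance $\bD$.

\begin{theorem}\label{ThEnv}
$\bQ$ is invariant for the Markov chain $\cT^{X_n}\omega$. Let $\Phi$ be a bounded measurable function of finitely many $\omega_x$ and let $\eps>0$. Then for a.e. $\omega$
$$\sup_A\Big|\EXP_\omega\Big[\Phi(\cT^{X_n}\omega);\ \frac{X_n-nv}{\sqrt n}\in A\Big]-\bQ(\Phi)\,\mathfrak N(A)\Big|=O(n^{-\beta+\eps}),$$
where $A$ runs over all products of $d$ intervals, bounded or not. In particular, for a.e. $\omega$ the $\Prob_\omega$-law of $\cT^{X_n}\omega$ converges weakly to $\bQ$.
\end{theorem}

The choice $A=\mathbb R^d$ gives the analogue of Lalley's theorem, and $\Phi=1$ gives the Berry--Esseen bound. An absolutely continuous invariant probability is unique \cite{Ko}, so $\bQ$ is the measure of \cite{BCR,Pe}. Our proofs do not use the results of these two papers.

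\section{Preliminaries.}\label{ScPrel}

The constants $c,C$ may depend on $\bP$ and on auxiliary exponents such as $q,\eps,\delta,B$. We take $q\ge2$ and write $\br a=1+|a|$. We often use Jensen's inequality in the form $\|\EXP_\omega\Psi\|_q\le(\rE|\Psi|^q)^{1/q}$. In particular, $\|\Prob_\omega(\cA)\|_q\le\rP(\cA)^{1/q}$.

\subsection{Space-time kernels.}
We always write $\xi=(s,y)$ and $\zeta=(t,x)$. For $\xi,\zeta\in\LL$ let
\begin{gather*}
p(\xi,\zeta)=p_{t-s}(y,x)=\Prob_{\omega,y}(X_{t-s}=x),\\
H(\xi,\zeta)=\Prob_{\omega,y}(T_{x_1}=t-s,\ X_{t-s}=x),\qquad h(y,x)=\sum_sH((s,y),\zeta).
\end{gather*}
Both $p$ and $H$ vanish if $t<s$, and we put $H=0$ if $x_1<y_1$. For $k\ge y_1$, $H(\xi,\cdot)$ is a probability on $\LL_k$, and $h(y,\cdot)$ is the law of $X_{T_k}$ on $L_k$. They are $\cF_{k-1}$-measurable. For $K\in\{p,H\}$ the strong Markov property gives
\begin{equation}\label{EqCK}
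K(\xi,\zeta)=\sum_{\xi'\in\LL_k}H(\xi,\xi')K(\xi',\zeta),\qquad y_1\le k\le x_1 .
\end{equation}

Let $\mathbf u=(1,v)/v_1$ and $\zeta^\perp=\zeta-x_1\mathbf u$. Note that $|\zeta^\perp|\asymp|x-tv|$. Let $S_j=(\tau_j,X_{\tau_j})$. By Theorem \ref{ThReg}, $(S_j-S_1)^\perp$ is a sum of centered i.i.d. vectors with all moments. The inequalities of Doob and Marcinkiewicz--Zygmund, together with the moments of $\tau_{j+1}-\tau_j$, give
\begin{equation}\label{EqLoc}
\rE\max_{n\le\tau_{k+1}}|(n,X_n)^\perp|^q\le C\br k^{q/2},\qquad k\ge0 .
\end{equation}
The time $k$ and all visits to $L_k$ precede $\tau_{k+1}$. Theorem \ref{ThReg}(b) also gives the backtracking estimate
\begin{equation}\label{EqBack}
\rP(T_{-w}<\infty)\le Ce^{-cw},\qquad w\ge0.
\end{equation}

\subsection{The Gaussian kernel.}
Errors will be measured by the weight
$$W(\zeta)=\br{x_1}^{-(d+1)/2}[\zeta]^{-d-2},\qquad\text{where }\ [\zeta]=1+|\zeta^\perp|\br{x_1}^{-1/2}.$$
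The lattice $\LL_j$ is $d$-dimensional, so for $j\ge1$
\begin{equation}\label{EqSum1}
\sum_{\zeta\in\LL_j}[\zeta]W(\zeta)\le Cj^{-1/2},\qquad\sup_{x\in L_j}\sum_t[\zeta]W(\zeta)\le Cj^{-d/2}.
\end{equation}
Multiplying these bounds we get
\begin{equation}\label{EqSum2}
\sum_{x\in L_j}\Big(\sum_t[\zeta]W(\zeta)\Big)^2\le Cj^{-(d+1)/2}.
\end{equation}
For real $\zeta$ with $|\zeta|\ge1/2$ we have
$$g\le C\br{x_1}^{1/2}W,\qquad|\nabla g|\le CW,\qquad|\mathbf u\cdot\nabla g|\le C\br{x_1}^{-1/2}W .$$
This follows by differentiation in the cone $|x-tv|\le v_1t/2$, where $t\asymp x_1$. Outside this cone $g$ and $\nabla g$ are exponentially small in $|\zeta|$. Consequently, for $\zeta,\eta\in\LL$,
\begin{equation}\label{EqG1}
W(\zeta+\eta)+|g(\zeta+\eta)-g(\zeta)|\le C\br\eta^CW(\zeta).
\end{equation}
Indeed, the bound on $W(\zeta+\eta)$ follows from the definition and implies $W(\zeta)\ge c\br\zeta^{-C}$. The bound on $g$ is therefore trivial for $|\eta|\ge|\zeta|/2$, and otherwise it follows from the mean value theorem. Moving first along $\mathbf u$ and then within a layer, we also obtain, for $m\ge1$, $0\le j\le m/2$, $\zeta\in\LL_m$ and $\xi\in\LL_{m-j}$,
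\begin{equation}\label{EqG2}
|g(\zeta)-g(\xi)|\le Cm^{-(d+1)/2}\br j^{1/2}[\zeta-\xi].
\end{equation}

\subsection{A renewal estimate.}
For $K\in\{p,H\}$ let $\hat K(\zeta)$ be the $\hP$-probability of the event which defines $K(0,\zeta)$. Put $c_p=1$ and $c_H=v_1$.

\begin{lemma}\label{LmRen}
$|\hat K(\zeta)-c_Kg(\zeta)|\le CW(\zeta)$ for all $\zeta\in\LL$.
\end{lemma}

\begin{proof}
Let $\mu=\hE\tau_1$ and $U(\zeta)=\sum_{j\ge0}\hP(S_j=\zeta)$. Decomposing at the last regeneration time we get $\hat p=U*a_p$ and $\hat H=U*a_H$, where
$$a_p(\zeta)=\hP(t<\tau_1,X_t=x),\qquad a_H(\zeta)=\hP(T_{x_1}=t<\tau_1,X_t=x).$$
These kernels decay faster than any power of $|\zeta|$. Their total masses are $\mu$ and $\hE X_{\tau_1}\cdot e_1=v_1\mu$. By \eqref{EqG1} it suffices to show that $U=g/\mu+O(W)$.

If $t\le0$ or $|x-tv|\ge|\zeta|^{2/3}$, then $U$ and $g$ are $O(\br\zeta^{-B})$ for every $B$, by \eqref{EqLoc}. So we may assume that $t\asymp x_1\asymp|\zeta|$ is large.

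Under $\hP$, $S_1$ takes each of the values $(1,e_1)$, $(4,2e_1)$ and $(2,e_1\pm e_i)$, $i\ge2$, with positive probability. Their differences generate $\LL$, which has index $2$ in $\ZZ^{d+1}$. Let $\mathbf m=\mu(1,v)$ and $\Gamma$ be the mean and the covariance of $S_1$. The classical local expansion \cite[Theorem 22.1]{BR} gives, for each $B$,
$$\big|\hP(S_j=\zeta)-2\varphi_{j\Gamma}(\zeta-j\mathbf m)\big|\le Cj^{-(d+2)/2}\br{(\zeta-j\mathbf m)/\sqrt j}^{-B}.$$
Let $j_0=t/\mu$. Then $|\zeta-j\mathbf m|\asymp|j-j_0|+|\zeta^\perp|$. Hence the terms with $|j-j_0|>j_0/2$ contribute less than any power of $1/t$. For the other $j$ and for $|u-j|\le1$, differentiation in the mean and in the covariance gives
$$\big|\varphi_{j\Gamma}(\zeta-j\mathbf m)-\varphi_{j_0\Gamma}(\zeta-u\mathbf m)\big|\le Ct^{-(d+2)/2}\br{(\zeta-j\mathbf m)/\sqrt t}^{-B}.$$
Summing over $j$ we get $U(\zeta)=2\int_{\mathbb R}\varphi_{j_0\Gamma}(\zeta-u\mathbf m)\,du+O(W(\zeta))$. The map $(t,x)\mapsto x-tv$ has kernel $\mathbb R\mathbf m$ and sends the Gaussian law with covariance $j_0\Gamma$ to the one with covariance $t\bD$. So the integral equals $\varphi_{t\bD}(x-tv)/\mu$.
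\end{proof}

\subsection{Exposing the environment.}
Enumerate each layer $L_k$ as $z^1,z^2,\dots$, and for $z=z^i$ set
$$\Delta_zF=\bE[F\,|\,\cF_{k-1},\omega_{z^1},\dots,\omega_{z^i}]-\bE[F\,|\,\cF_{k-1},\omega_{z^1},\dots,\omega_{z^{i-1}}].$$
The operator $\Delta_z$ commutes with multiplication by $\cF_{k-1}$-measurable functions, and it annihilates functions which do not depend on $\omega_z$. The inequalities of Burkholder and Minkowski give
\begin{equation}\label{EqBurk}
\big\|\bE[F|\cF_n]-\bE[F|\cF_k]\big\|_q^2\asymp\Big\|\sum_{k<z_1\le n}(\Delta_zF)^2\Big\|_{q/2}\le\sum_{k<z_1\le n}\|\Delta_zF\|_q^2 .
\end{equation}
(Expose $i$ sites of each layer one by one and the rest of that layer at once, then let $i\to\infty$.)

\begin{lemma}\label{LmLayer}
Let $K\in\{p,H\}$, $\xi\in\LL_k$, $z\in L_k$ and $x_1\ge k$. Then

(a) $\big\|\bE[K(\xi,\zeta)|\cF_k]-c_Kg(\zeta-\xi)\big\|_q\le CW(\zeta-\xi)$;

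(b) $\|\Delta_zK(\xi,\zeta)\|_q\le C\br{z-y}^{-2d}\,W(\zeta-\xi)$.
\end{lemma}

\begin{proof}
We may take $\xi=0$ and $t\ge0$. Let $\cA$ be the event which defines $K(0,\zeta)$, and consider the following function of the path:
$$\Psi=1_{\cA\cap\{\tau_1>t\}}+\hat K(\zeta-S_1)-c_Kg(\zeta).$$
By Theorem \ref{ThReg}(a), $\bE[K(0,\zeta)|\cF_0]-c_Kg(\zeta)=\bE[\EXP_\omega\Psi|\cF_0]$. The event $\cA$ is empty unless $|x|\le t$. Hence Lemma \ref{LmRen}, \eqref{EqG1} and the moments of $\tau_1$ give $(\rE|\Psi|^q)^{1/q}\le CW(\zeta)$ for every $q$. This proves (a).

The quantity $\EXP_\omega[\Psi;\,z\text{ is never visited}]$ does not depend on $\omega_z$. Therefore
$$\Delta_zK(0,\zeta)=\Delta_z\EXP_\omega\Psi=\Delta_z\EXP_\omega[\Psi;\,z\text{ is visited}].$$
A visit to $z\in L_0$ forces $\tau_1>|z|$, so (b) follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{An upper bound for the hitting probabilities.}\label{ScUpper}

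\subsection{Collisions of two walks.}
Estimates of the following kind are central in \cite{BZ,RS,Be}. We need all moments, but any exponent smaller than $1$ would do in place of $2/3$.

\begin{lemma}\label{LmColl}
Let $I_n(y)=\sum_{x:\,0\le x_1-y_1\le n}h(y,x)^2$. Then $\|I_n(y)\|_q\le Cn^{2/3}$ for $n\ge1$.
\end{lemma}

\begin{proof}
Run two independent walks $X,X'$ from $0$ in the same environment. Let $\mathcal N$ be the number of $k\in[0,n]$ for which they first hit $L_k$ at the same site. Then $I_n(0)$ is the quenched mean of $\mathcal N$. Let $\theta_n$ be the annealed probability that both walks reach $L_n$ before $L_{-1}$ and that there is no such coincidence for $1\le k\le n$.

The quenched probability that the $i$-th coincidence occurs at a given $x\in L_k$ is $\cF_{k-1}$-measurable. The quenched probability of the event defining $\theta_n$, translated to $x$, is independent of $\cF_{k-1}$. Hence the annealed probability of $\{\mathcal N=i\}$ is at least $\theta_n$ times that of $\{\mathcal N\ge i\}$. It follows that $\|I_n\|_q\le C/\theta_n$, and it remains to prove that $\theta_n\ge cn^{-2/3}$.

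Force $X'$ to begin with $b$ steps in direction $e_2$, at a cost of at most a factor $\kappa^b$. A pair of disjoint paths has the same annealed probability in one environment as in two independent ones. So it suffices to find $b$ such that, for independent $X,X'$ with law $\hP$, the paths $X$ and $be_2+X'$ stopped at $L_n$ are disjoint with probability at least $cn^{-2/3}$.

Let $0=\Lambda_0<\Lambda_1<\dots$ be the layers at which both walks regenerate. The pairs of pieces between them are i.i.d. Moreover $\Lambda_1$ has all moments. To see this, repeatedly advance the lagging walk until it regenerates at or beyond the current regeneration layer of the other. The overshoots have uniformly bounded conditional moments. Each of them vanishes with conditional probability at least $c$, since under $\hP$ the walk regenerates at $L_k$ with probability $\rP(T_k<T_{-1})\ge c$.

Let $\nu_i$ be the total number of steps of the two walks between $\Lambda_{i-1}$ and $\Lambda_i$. It has all moments, since $\nu_1\le\tau_{\Lambda_1}+\tau'_{\Lambda_1}$. Let $Y_i$ be the difference of the second coordinates of $be_2+X'$ and $X$ on arrival at layer $\Lambda_i$, and let $\chi_i=Y_i-Y_{i-1}$. The pairs $(\chi_i,\nu_i)$ are i.i.d., their law is invariant under $\chi\mapsto-\chi$, $|\chi|\le\nu$, and $\chi\not\equiv0$. The two stopped paths are disjoint on the event
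$$\cA=\{\nu_i\le Y_{i-1}/2\text{ for all }1\le i\le n\}.$$
Let $f(a)=a-\sqrt a$. By Taylor's formula and symmetry, if $a_0$ is large and $a\ge a_0$, then
$$E[f(a+\chi)-f(a_0);\,\nu\le a/2]\ge f(a)-f(a_0)-aP(\nu>a/2)+ca^{-3/2},$$
and the right side is at least $f(a)-f(a_0)$. So $F=(f-f(a_0))_+$ satisfies $E[F(a+\chi);\nu\le a/2]\ge F(a)$ for all $a>0$. Taking $b>a_0$ and iterating,
$$0<F(b)\le E[Y_n;\cA]\le(EY_n^4)^{1/4}P(\cA)^{3/4}\le C\sqrt n\,P(\cA)^{3/4}.\qedhere$$
\end{proof}

\subsection{A closed inequality for the mass of small cells.}

\begin{lemma}\label{LmUpper}
For all $q,\eps,B$ and all $\zeta\in\LL_k$, $k\ge0$,
$$\|H(0,\zeta)\|_q\le C\br k^{-d/2+\eps}[\zeta]^{-B}.$$
\end{lemma}

\begin{proof}
By \eqref{EqLoc}, $\|H(0,\zeta)\|_q\le C[\zeta]^{-B}$ for every $B$. Taking a weighted geometric mean of two bounds, we see that it suffices to treat $B=0$.

Fix $\delta\in(0,1/2)$. For large $N$ set $r=\lceil N^\delta\rceil$ and $\lambda=N^{\delta/(40d)}$. A \emph{cell} is a set $J=\{\xi\in\LL_k:|\xi-\xi_J|\le\sqrt r\}$ with $\xi_J\in\LL_k$. Define
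$$M=\max_{0\le k\le N}\ \sup_{J\subset\LL_k}\ (1+k/r)^{d/2}H(0,J).$$
Then $1\le M\le(2N)^{d/2}$. We shall show that $\|M\|_q\le CN^\delta$ for all large $q$. This gives $\|H(0,\zeta)\|_q\le CN^\delta(r/N)^{d/2}$ on $\LL_N$, and the lemma follows since $\delta$ is arbitrary.

Let $\cG$ be the event that the following bounds hold for all $\xi,\zeta\in\LL$ with $|\xi|,|\zeta|\le N^3$ and $y_1\le x_1$, all $z\in L_{y_1}$, and all $1\le j\le N$:
\begin{gather}
\big|\bE[H(\xi,\zeta)|\cF_{y_1}]-v_1g(\zeta-\xi)\big|\le\lambda W(\zeta-\xi),\label{Good1}\\
|\Delta_zH(\xi,\zeta)|\le\lambda\br{z-y}^{-d}W(\zeta-\xi),\qquad I_j(y)\le\lambda j^{2/3},\label{Good2}\\
H\big(\xi,\{\xi'\in\LL_{y_1+j}:|(\xi'-\xi)^\perp|>\lambda\sqrt j\}\big)\le N^{-100d}.\label{Good3}
\end{gather}
By Lemmas \ref{LmLayer} and \ref{LmColl}, \eqref{EqLoc} and Markov's inequality, $\bP(\cG^c)$ decays faster than any power of $N$. On $\cG$, the cells with $|\xi_J|>N^2$ do not affect $M$, by \eqref{Good3}. There remain at most $CN^{2d+1}$ cells. Fix one of them, say $J\subset\LL_n$.

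\smallskip
(I) \emph{Reduction to a square function.} Put $m=n+r$ and choose $\zeta\in\LL_m$ with $|(\zeta-\xi_J)^\perp|\le C$. Then $g(\zeta-\xi)\ge cr^{-d/2}$ for $\xi\in J$. By \eqref{EqCK} and \eqref{Good1},
$$\bE[H(0,\zeta)|\cF_n]\ge cr^{-d/2}H(0,J)\quad\text{on }\cG .$$
Lemma \ref{LmLayer}(a) gives $\|\bE[H(0,\zeta)|\cF_0]\|_q\le Cm^{-d/2}$. So by \eqref{EqBurk}
\begin{equation}\label{EqCell}
\big\|(m/r)^{d/2}H(0,J)1_\cG\big\|_q\le C+Cm^{d/2}\|\Sigma\|_q,\quad\ \Sigma^2=\sum_{1\le z_1\le n}(\Delta_zH(0,\zeta))^2 .
\end{equation}
Since $H\le1$, \eqref{EqBurk} also gives $\|\Sigma\|_{2q}\le C$. Hence $m^{d/2}\|\Sigma1_{\cG^c}\|_q\le C$. In steps (II) and (III) we work on $\cG$. For $y\in L_k$ let
$$f_k(y)=\sum_{s\le t}H(0,(s,y))\,W(\zeta-(s,y)).$$
Only points with $|y|\le s\le t$ contribute, so \eqref{Good2} and \eqref{Good3} apply to them. By \eqref{EqCK}, \eqref{Good2} and Young's inequality,
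$$\Sigma^2\le C\lambda^2\sum_{k=1}^n\sum_{y\in L_k}f_k(y)^2 .$$

(II) \emph{The layers $k\le m/2$.} Here $f_k(y)\le Cm^{-(d+1)/2}h(0,y)$. By \eqref{Good2} these layers contribute at most $C\lambda m^{-d-1/3}$ to the double sum.

\smallskip
(III) \emph{The layers $m/2<k\le n$.} Split them into consecutive blocks $k_0\le k<k_0+r$, the last of which may be shorter. Fix a block and put $j=m-k_0\ge r$. In this block $j/2\le m-k\le j$. So if $\xi\in\LL_{k_0}$, $\xi'\in\LL_k$ and $|(\xi'-\xi)^\perp|\le\lambda\sqrt r$, then $W(\zeta-\xi')\le C\lambda^{d+2}W(\zeta-\xi)$. Now \eqref{EqCK} and \eqref{Good3} give
\begin{equation}\label{EqBlock}
f_k(y')\le C\lambda^{d+2}\sum_{y\in\mathcal B(y')}f_{k_0}(y)h(y,y')+f_k^*(y'),
\end{equation}
where $\mathcal B(y')\subset L_{k_0}$ is a ball of radius $\lambda\sqrt r$, $f_k^*\ge0$, and $\sum_{y'}f_k^*(y')\le N^{-100d}$.

Each cell in $\LL_{k_0}$ has mass at most $CM(r/m)^{d/2}$. Each point of $\LL_{k_0}$ lies in at least $cr^{d/2}$ cells, and $W(\zeta-\cdot)$ varies on a cell by a bounded factor. Averaging over the cells and using \eqref{EqSum1}, we obtain
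\begin{gather*}
\sum_{y\in L_{k_0}}f_{k_0}(y)\le CMm^{-d/2}j^{-1/2},\\
\sum_{y\in\mathcal B(y')}f_{k_0}(y)\le CMm^{-d/2}(\lambda\sqrt r)^{d-1}j^{-d/2}.
\end{gather*}
By the Cauchy--Schwarz inequality, the square of the sum in \eqref{EqBlock} is at most
$$\Big(\sum_{y\in\mathcal B(y')}f_{k_0}(y)\Big)\sum_{y\in L_{k_0}}f_{k_0}(y)h(y,y')^2 .$$
We sum this over all sites $y'$ of the block and use $I_r(y)\le\lambda r^{2/3}$. The block contributes to the double sum at most
$$C\lambda^{3d+4}M^2m^{-d}\,r^{-1/3}(r/j)^{(d+1)/2}+N^{-100d}.$$
The values of $j$ for different blocks are at least $r$ and differ by multiples of $r$. As $(d+1)/2>1$, the factors $(r/j)^{(d+1)/2}$ have a bounded sum.

\smallskip
(IV) \emph{Conclusion.} We have shown that $\Sigma\le C\lambda^{3d}r^{-1/6}m^{-d/2}M$ on $\cG$. Insert this into \eqref{EqCell} and add the $q$-th powers over the cells. We get
$$\|M\|_q\le CN^{(2d+1)/q}\big(1+\lambda^{3d}r^{-1/6}\|M\|_q\big).$$
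If $(2d+1)/q\le\delta/20$, the coefficient of $\|M\|_q$ on the right is $O(N^{-\delta/24})$. Since $\|M\|_q$ is finite, it follows that $\|M\|_q\le CN^\delta$.
\end{proof}

\section{Loss of memory of the starting point.}\label{ScMemory}

Let
$$\Theta_n(y)=\max_{|e|=1}\sum_x|p_n(y,x)-p_{n-1}(y+e,x)|.$$
By the Markov property, $\Theta_n(y)$ is nonincreasing in $n$.

\begin{lemma}\label{LmEnt}
There is $\gamma_0>0$ such that $\bE\Theta_n(0)\le Cn^{-\gamma_0}$.
\end{lemma}

\begin{proof}
Let $n$ be large and let $\mathfrak h_n(y)$ be the entropy of $p_n(y,\cdot)$. The difference
$$\mathfrak h_n(y)-\sum_e\omega_y(e)\mathfrak h_{n-1}(y+e)$$
is the $\omega_y$-average of the relative entropies of $p_{n-1}(y+e,\cdot)$ with respect to $p_n(y,\cdot)$. By Pinsker's inequality it is at least $\frac\kappa2\Theta_n(y)^2$. Telescoping along the walk, we find that in every environment
\begin{equation}\label{EqEnt}
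\EXP_\omega\sum_{i<n}\Theta_n(X_i)^2\le\EXP_\omega\sum_{i<n}\Theta_{n-i}(X_i)^2\le\frac2\kappa\,\mathfrak h_n(0)\le C\ln n .
\end{equation}

We now pass from the visited sites to a $\bP$-typical site. Let $w$ be the largest integer with $\kappa^w\ge n^{-1/2}$. Let $\underline\Theta(y)$ be the infimum of $\Theta_n(y)$ over all changes of $\omega$ in the layers $k<y_1-w$. Such changes only affect walks which reach $L_{y_1-w-1}$. So by \eqref{EqBack}
$$\bE\Theta_n(0)\le\bE\underline\Theta(0)+Ce^{-cw}.$$
For $0\le k\le v_1n/4$ we have $\rP(T_k\le n/2)\ge1/2$. After $T_k$ the walk makes $w$ consecutive steps $e_1$ with quenched probability at least $\kappa^w$. Also, $\underline\Theta(y+we_1)$ is independent of $\cF_{k-1}$ for $y\in L_k$. Hence
$$\rE\big[\Theta_n(X_{T_k+w})^2;\ T_k\le n/2\big]\ge\tfrac12\kappa^w\,\bE\big[\underline\Theta(0)^2\big].$$
The times $T_k+w$ are distinct. Summing over $k$ and using \eqref{EqEnt}, we get $\bE[\underline\Theta(0)^2]\le Cn^{-1/2}\ln n$. Since $w\ge c\ln n$, the lemma follows.
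\end{proof}

\begin{lemma}\label{LmMemory}
For each $q$ there is $\gamma\in(0,1/2)$ such that for all $j\ge2$, $\zeta\in\LL_m$ and $\eta\in\LL_0$
$$\sum_{\xi\in\LL_{m-j}}\|H(\xi,\zeta)-H(\xi+\eta,\zeta)\|_q\le C|\eta|\,j^{-\gamma}.$$
\end{lemma}

\begin{proof}
The vectors $(1,\pm e_i)$, $i\ge2$, generate $\LL_0$. By the triangle inequality we may assume that $\eta$ is one of them. Let $n=\lfloor j/2\rfloor$. The walks started from $\xi$ and $\xi+\eta$ cannot reach $L_m$ by the time $s+n$. The Markov property at that time gives
$$|H(\xi,\zeta)-H(\xi+\eta,\zeta)|\le\Theta_n(y)\max_{|y'-y|\le n}H((s+n,y'),\zeta).$$
The maximum is over $O(j^d)$ points, each at least $j/2$ layers before $\zeta$. By Lemma \ref{LmUpper}, applied with a large moment, its $L^{2q}$ norm is at most $Cj^{-d/2+\eps}$. Since $\Theta_n\le2$, Lemma \ref{LmEnt} gives $\|\Theta_n\|_{2q}\le Cj^{-\gamma_0/(2q)}$. We use these bounds for the $O(j^{d/2+d\eps})$ points $\xi$ with $[\zeta-\xi]\le j^\eps$. The other points contribute $O(1/j)$ by Lemma \ref{LmUpper}. It remains to take $\eps$ small.
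\end{proof}

\section{Proof of Theorem \ref{ThHit}.}\label{ScHit}

\subsection{The error term.}
The function $\pi$ will be the limit of the stationary fields
$$\pi_j(x)=\sum_{y\in L_{x_1-j}}h(y,x),\qquad j\ge0 .$$
By Lemma \ref{LmUpper}, $\|\pi_j(x)\|_{q'}\le C\br j^\eps$ for all $q'$ and $\eps$.

Fix $q$, a large integer $N$, and an integer $b\in[0,N]$. In this section $a\lesssim a'$ means that $a\le C_\eps N^\eps a'$ for every $\eps>0$, uniformly in $N$, $b$ and the points involved. For $x_1\ge-b$ write $\pi^b(x)=\pi_{x_1+b}(x)$. Define
$$E_\zeta(\xi)=H(0,\xi)-v_1g(\zeta)\pi^b(y),\qquad E(\xi)=E_\xi(\xi).$$
For $\xi\in\LL_k$, $0\le k\le N$, these variables are $\cF_{k-1}$-measurable, and each of their $L^{q'}$ norms is $\lesssim1$. By \eqref{EqCK},
\begin{equation}\label{EqFlow}
E(\zeta)=\sum_{\xi\in\LL_k}E_\zeta(\xi)H(\xi,\zeta),\qquad0\le k\le x_1 .
\end{equation}
Let $\cE$ be the smallest number in $[1,\infty)$ such that
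$$\|E(\xi)\|_q\le\cE\,\br k^{-d/2-\beta}\quad\text{for all }\xi\in\LL_k,\ 0\le k\le N .$$
Our goal is to show that $\cE\lesssim1$. By \eqref{EqG2}, for $1\le j\le m/2\le N/2$, $\zeta\in\LL_m$ and $\xi\in\LL_{m-j}$, we have for every $q'$
\begin{equation}\label{EqE1}
\|E_\zeta(\xi)-E(\xi)\|_{q'}\lesssim m^{-d/2}\sqrt{j/m}\;[\zeta-\xi],
\end{equation}
and therefore
\begin{equation}\label{EqE2}
\|E_\zeta(\xi)\|_q\lesssim m^{-d/2}\big(m^{-\beta}\cE+\sqrt{j/m}\big)[\zeta-\xi].
\end{equation}
The following rule lets us estimate products without changing $q$. Suppose that $\|F\|_q\lesssim a$ with $a\ge N^{-2d}$, that $\|F\|_{2q}\lesssim1$, and that $\|Y\|_{q'}\lesssim a'$ for every $q'$. Then
\begin{equation}\label{EqProd}
\|FY\|_q\lesssim aa'.
\end{equation}
To prove it, split according to whether $|Y|\le N^\eps a'$, and use the inequalities of H\"older and Markov on the complement. Finally, the exponent $\beta$ arises from the bounds
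\begin{equation}\label{EqBeta}
\sum_{j=1}^mj^{-(d-1)/2}\lesssim m^{1-2\beta}\quad(m\le N),\qquad\sum_{j\ge l}j^{-(d+1)/2}\le Cl^{-2\beta}.
\end{equation}

\subsection{The smoothed error.}
Let $\bar H(\zeta)=\bE H(0,\zeta)$. It is a probability on each $\LL_k$, $k\ge0$. By Lemma \ref{LmLayer}(a) we have $\bar H=v_1g+O(W)$, so that lemma remains true with $\bar H$ in place of $v_1g$.

\begin{lemma}\label{LmSmooth}
If $1\le l\le m/4$, $m\le N$ and $\zeta\in\LL_m$, then
$$\Big\|\sum_{\xi\in\LL_{m-l}}E(\xi)\bar H(\zeta-\xi)\Big\|_q\lesssim m^{-d/2-\beta}\big(l^{-\beta}\cE+\sqrt l\big).$$
\end{lemma}

\begin{proof}
Let $F=\sum_{\xi\in\LL_k}a(\xi)H(\xi,\zeta)$, where the $a(\xi)$ are $\cF_{k-1}$-measurable. Then $\Delta_zF=\sum_\xi a(\xi)\Delta_zH(\xi,\zeta)$ for $z\in L_k$. Suppose that $\|a(\xi)\|_{2q}\lesssim\alpha(\xi)$, or that $\|a(\xi)\|_q\lesssim\alpha(\xi)$ and \eqref{EqProd} applies. Then Lemma \ref{LmLayer}(b) and Young's inequality give
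\begin{equation}\label{EqIncr}
\sum_{z\in L_k}\|\Delta_zF\|_q^2\lesssim\sum_{y\in L_k}\Big(\sum_s\alpha(\xi)W(\zeta-\xi)\Big)^2 .
\end{equation}
We use this three times, each time together with \eqref{EqSum2}, \eqref{EqBurk} and \eqref{EqBeta}. Put $m'=\lfloor m/2\rfloor$ and $n=m-l$.

First let $F=H(0,\zeta)$ and $1\le k\le m'$. By Lemma \ref{LmUpper} we may take $\alpha=k^{1/2}W$, and the right side of \eqref{EqIncr} is at most $Cm^{-d-1}k^{-(d-1)/2}$. Using Lemma \ref{LmLayer}(a) for $\bE[F|\cF_0]$, we get
$$\big\|\bE[H(0,\zeta)|\cF_{m'}]-v_1g(\zeta)\big\|_q\lesssim m^{-d/2-\beta}.$$

Next let $F=\pi^b(x)$ and $-b<k\le m'$. Now $a(\xi)=\pi^b(y)$ and $\alpha=1$, so the right side of \eqref{EqIncr} is at most $C(m-k)^{-(d+1)/2}$. Since $F=\sum_{\xi\in\LL_{-b}}H(\xi,\zeta)$, Lemma \ref{LmLayer}(a) and \eqref{EqSum1} give $\|\bE[F|\cF_{-b}]-1\|_q\le Cm^{-1/2}$. Hence $\|\bE[\pi^b(x)|\cF_{m'}]-1\|_q\lesssim m^{-\beta}$. Together, the two estimates show that
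$$\big\|\bE[E(\zeta)|\cF_{m'}]\big\|_q\lesssim m^{-d/2-\beta}.$$

Finally let $F=E(\zeta)$, $m'<k\le n$ and $j=m-k$. By \eqref{EqFlow} and \eqref{EqE2}, the bound in \eqref{EqIncr} is $Cm^{-d}(m^{-2\beta}\cE^2+j/m)j^{-(d+1)/2}$. Summing over $l\le j\le m/2$ we obtain
$$\big\|\bE[E(\zeta)|\cF_n]\big\|_q\lesssim m^{-d/2-\beta}(l^{-\beta}\cE+1).$$

By \eqref{EqFlow}, $\bE[E(\zeta)|\cF_n]=\sum_{\xi\in\LL_n}E_\zeta(\xi)\,\bE[H(\xi,\zeta)|\cF_n]$. Replace the last conditional expectation by $\bar H(\zeta-\xi)$. By Lemma \ref{LmLayer}(a), \eqref{EqE2}, \eqref{EqProd} and \eqref{EqSum1}, the cost is $\lesssim l^{-1/2}m^{-d/2}(m^{-\beta}\cE+\sqrt{l/m})$. Then replace $E_\zeta(\xi)$ by $E(\xi)$. By \eqref{EqE1} and \eqref{EqLoc}, the cost is $\lesssim m^{-d/2}\sqrt{l/m}$. As $\beta\le1/2$, the lemma follows.
\end{proof}

\subsection{Removing the smoothing.}
Fix $\delta\in(0,1/2)$ and let $\gamma$ be as in Lemma \ref{LmMemory}. Set $r=\lceil N^\delta\rceil$ and $l=\lceil r^\gamma\rceil$. Let $\zeta\in\LL_m$, $0\le m\le N$. If $m<8r$, then Lemma \ref{LmUpper} gives $\br m^{d/2+\beta}\|E(\zeta)\|_q\lesssim\sqrt r$. So suppose that $m\ge8r$, and put $n=m-r$.

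Choose $\eta_0\in\LL_l$ with $|\eta_0^\perp|\le C$. Then $\phi(\eta)=\bar H(\eta_0+\eta)$ is a probability on $\LL_0$, and $\sum\phi(\eta)|\eta|\le C\sqrt l$. By \eqref{EqFlow}, $E(\zeta)=Z_1+Z_2+Z_3$, where
\begin{align*}
Z_1&=\sum_{\xi\in\LL_n}\big(E_\zeta(\xi)-E(\xi)\big)H(\xi,\zeta),\\
Z_2&=\sum_{\xi'\in\LL_n}\Big(\sum_{\xi\in\LL_n}E(\xi)\phi(\xi'-\xi)\Big)H(\xi',\zeta),\\
Z_3&=\sum_{\eta\in\LL_0}\phi(\eta)\sum_{\xi\in\LL_n}E(\xi)V_\eta(\xi),\qquad V_\eta(\xi)=H(\xi,\zeta)-H(\xi+\eta,\zeta).
\end{align*}
By \eqref{EqE1} and Lemma \ref{LmUpper}, $\|Z_1\|_q\lesssim m^{-d/2-\beta}\sqrt r$. The inner sum in $Z_2$ is the sum of Lemma \ref{LmSmooth} at the point $\xi'+\eta_0$, whose layer lies in $[7m/8,m]$. So \eqref{EqProd} and Lemma \ref{LmUpper} give
$$\|Z_2\|_q\lesssim m^{-d/2-\beta}\big(l^{-\beta}\cE+\sqrt l\big).$$

We cannot use \eqref{EqProd} for $Z_3$, because $\gamma$ depends on $q$. Instead we show that $E(\xi)$ and $V_\eta(\xi)$ can be decoupled. Let $w=\lceil N^\theta\rceil$, where $0<\theta<\delta$. Call a quantity \emph{negligible} if it is $O(N^{-B})$ for every $B$.

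Apply \eqref{EqFlow} to $E(\xi)$ with $k=n-w$. Using $H\le1$, we get $|E(\xi)|\le E^*+E^{**}$, where
$$E^*=\sum_{\xi'\in\LL_{n-w}:\ |(\xi-\xi')^\perp|\le w}|E_\xi(\xi')|$$
and $E^{**}$ is the sum of $|E_\xi(\xi')|H(\xi',\xi)$ over the other $\xi'$. The variable $E^*$ is $\cF_{n-w-1}$-measurable. It satisfies $\|E^*\|_{2q}\lesssim w^d$ and, by \eqref{EqE2}, $\|E^*\|_q\lesssim w^{d+1}m^{-d/2-\beta}\cE$. The norm $\|E^{**}\|_{2q}$ is negligible by Lemma \ref{LmUpper}.

Define $H^*$ and $V^*_\eta$ as $H$ and $V_\eta$, but counting only the paths which avoid $L_{n-w-1}$. Then $V_\eta^*(\xi)$ is independent of $\cF_{n-w-1}$. The difference $H-H^*$ is bounded both by $H$ and by the quenched probability of backtracking. So \eqref{EqBack} gives
$$\|H(\xi,\zeta)-H^*(\xi,\zeta)\|_{2q}\le Ce^{-cw}\|H(\xi,\zeta)\|_{2q}^{1/2},$$
and by Lemma \ref{LmUpper} the sum of these norms over $\xi\in\LL_n$ is negligible. By independence,
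$$\|E(\xi)V_\eta\|_q\le\|E^*\|_q\|V^*_\eta\|_q+\|E^*\|_{2q}\|V_\eta-V_\eta^*\|_{2q}+\|E^{**}\|_{2q}\|V_\eta\|_{2q}.$$
Sum this over $\xi$. The last two terms give a negligible amount, uniformly in $\eta$. To the first we apply Lemma \ref{LmMemory}. Averaging over $\eta$ and recalling that $\theta$ is arbitrary, we obtain
$$\|Z_3\|_q\lesssim m^{-d/2-\beta}\,\sqrt l\,r^{-\gamma}\,\cE .$$

Combining the three bounds and taking the supremum over $\zeta$, we arrive at
$$\cE\lesssim\big(l^{-\beta}+\sqrt l\,r^{-\gamma}\big)\cE+\sqrt r\lesssim N^{-\delta\gamma/4}\cE+N^{\delta/2}.$$
Since $\cE$ is finite, $\cE\le CN^\delta$.

\subsection{End of the proof.}
We have proved that for all $\delta>0$, $\zeta\in\LL_N$ and $N\le j\le2N$
\begin{equation}\label{EqPre}
\|H(0,\zeta)-v_1g(\zeta)\pi_j(x)\|_q\le CN^{-d/2-\beta+\delta}.
\end{equation}
Choose $\zeta$ with $|\zeta^\perp|\le C$, so that $g(\zeta)\ge cN^{-d/2}$, and compare two values of $j$. By stationarity, $\|\pi_j(0)-\pi_N(0)\|_q\le CN^{-\beta+\delta}$. Summing over dyadic scales, we see that $\pi_j(0)$ converges in every $L^q$ to a limit $\pi$, and that
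\begin{equation}\label{EqPi}
\|\pi-\pi_j(0)\|_q\le Cj^{-\beta+\delta}.
\end{equation}
Theorem \ref{ThHit} follows from \eqref{EqPre} and \eqref{EqPi}.\qed

\section{LLT for the walker's position.}\label{ScPos}

\subsection{The local factor.}
Write $\pi(x)=\pi(\cT^x\omega)$. This variable is $\cF_{x_1-1}$-measurable. Passing to the limit in the corresponding identity for $\pi_j$, we get $\pi(x)=\sum_{y\in L_k}\pi(y)h(y,x)$ for $k\le x_1$. Let $G(y,x)=\sum_np_n(y,x)$. By \eqref{EqCK}, the sum
\begin{equation}\label{EqRho}
\rho(x)=v_1\sum_{y\in L_k}\pi(y)G(y,x)=v_1\sum_{\xi\in\LL_k}\pi(y)p(\xi,\zeta),\qquad k\le x_1,
\end{equation}
does not depend on $k$. We set $\rho=\rho(0)$, so that $\rho(x)=\rho(\cT^x\omega)$.

The walk can be in its initial layer only before $\tau_1$. Hence, for all $q$ and $B$,
\begin{equation}\label{EqSame}
\|p(\xi,\zeta)\|_q\le C\br{\zeta-\xi}^{-B}\quad\text{if }y_1=x_1 .
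\end{equation}
Taking $k=x_1$ in \eqref{EqRho}, we conclude that $\rho$ has all moments. Taking $k=x_1-1$ and decomposing $G$ according to the last step, we get
\begin{equation}\label{EqInv}
\rho(x)=\sum_e\rho(x-e)\,\omega_{x-e}(e).
\end{equation}

\subsection{The quenched LLT.}
\begin{proof}[Proof of Theorem \ref{ThQLLT}]
Let $\zeta=(n,x)\in\LL$. By \eqref{EqLoc}, for every $B$,
\begin{equation}\label{EqTail}
\|R_n(x)\|_q\le C\br{(x-nv)/\sqrt n}^{-B}.
\end{equation}
If $x_1\ge v_1n/2$, then \eqref{EqCK} and \eqref{EqRho} give
$$R_n(x)=\sum_{\xi\in\LL_{x_1}}\Big(H(0,\xi)-v_1\pi(y)g(\xi)+v_1\pi(y)\big(g(\xi)-g(\zeta)\big)\Big)p(\xi,\zeta).$$
By Theorem \ref{ThHit}, \eqref{EqG2}, \eqref{EqSame} and H\"older's inequality,
$$\|R_n(x)\|_q\le Cn^{-d/2-\beta+\eps}.$$
For $x_1<v_1n/2$ this bound follows from \eqref{EqTail}. A weighted geometric mean of the two bounds gives, for all $q,\eps,B$,
\begin{equation}\label{EqLq}
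\|R_n(x)\|_q\le Cn^{-d/2-\beta+\eps/2}\br{(x-nv)/\sqrt n}^{-B-1}.
\end{equation}
Let $\mathcal C(\omega)$ be the best constant in \eqref{EqLLT}. For large $q$,
$$\bE\,\mathcal C^q\le C\sum_{n,x}n^{-\eps q/2}\br{(x-nv)/\sqrt n}^{-q}<\infty .$$

By \eqref{EqLq}, $\sum_x\bE R_n(x)\to0$. Since the sum of $g(n,x)$ over $x$ of the right parity tends to $1$, we get $\bE\rho=1$. By \eqref{EqInv}, if $\rho(x)=0$ then $\rho$ vanishes at all neighbours of $x$. So the event $\{\rho=0\}$ is shift invariant, and it has probability $0$.

Finally, Lemma \ref{LmLayer}(a) and \eqref{EqLoc} give the annealed LLT
$$|\rP(X_n=x)-g(n,x)|\le Cn^{-(d+1)/2}.$$
Hence both bounds leading to \eqref{EqLq} remain valid with $\rP(X_n=x)$ in place of $g(n,x)$.
\end{proof}

\section{Mixing for the environment seen by the particle.}\label{ScEnv}

\begin{lemma}\label{LmAver}
Let $\Phi$ be as in Theorem \ref{ThEnv} and let $F=\rho\Phi$. For all deterministic numbers $a(x)$ with $|a(x)|\le g(n,x)$,
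$$\Big\|\sum_xa(x)\big(F(\cT^x\omega)-\bE F\big)\Big\|_q\le Cn^{-\beta+\eps}.$$
\end{lemma}

\begin{proof}
Let $\rho_j=v_1\sum_{y\in L_{-j}}G(y,0)=v_1\sum_{y\in L_0}\pi_j(y)G(y,0)$. By \eqref{EqPi} and \eqref{EqSame}, $\|\rho-\rho_j\|_q\le Cj^{-\beta+\eps}$. Consider the cylinder
$$\mathcal Z_j=\{x:|x-x_1v/v_1|\le j^{1/2+\eps}\},$$
and let $\rho_j'$ be the contribution to $\rho_j$ of the paths contained in $\mathcal Z_j$. Translating the starting points to the origin, we get
$$\bE(\rho_j-\rho_j')\le\rE\Big[\tau_{j+1};\ \max_{i\le\tau_{j+1}}|(i,X_i)^\perp|>\tfrac12j^{1/2+\eps}\Big].$$
By \eqref{EqLoc} this decays faster than any power of $j$. So does $\|\rho_j-\rho_j'\|_q$, by interpolation, since $0\le\rho_j'\le\rho_j$. Hence $F_j=\bE[F\,|\,\omega_x,\,x\in\mathcal Z_j]$ satisfies
$$\|F-F_j\|_q\le Cj^{-\beta+\eps}.$$

Put $F_{1/2}=\bE F$. Write $F-\bE F$ as the sum of $F_j-F_{j/2}$ over $j=1,2,4,\dots$, $j\le n$, plus a remainder of norm $O(n^{-\beta+\eps})$. The term with index $j$ is centered, has norm $O(j^{-\beta+\eps})$, and depends only on the environment in $\mathcal Z_j$. Each layer splits into $O(j^{(1/2+\eps)(d-1)})$ residue classes such that, within a class, the cylinders $x+\mathcal Z_j$ are disjoint. Apply the Marcinkiewicz--Zygmund inequality in each class and the Cauchy--Schwarz inequality over the classes. The term with index $j$ contributes at most
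$$Cj^{-\beta+(d-1)/4+d\eps}\sum_k\Big(\sum_{x\in L_k}g(n,x)^2\Big)^{1/2}\le Cj^{-\beta+d\eps}(j/n)^{(d-1)/4}.$$
Since $\beta\le(d-1)/4$, the sum over $j$ is at most $Cn^{-\beta+d\eps}$. As $\eps$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThEnv}]
The invariance of $\bQ$ follows from \eqref{EqInv} and the stationarity of $\bP$. Let $A_n$ be the set of $x\in[-2n,2n]^d$ with $(n,x)\in\LL$ and $(x-nv)/\sqrt n\in A$. By Theorem \ref{ThQLLT}, a.s. and uniformly in $A$,
$$\EXP_\omega\big[\Phi(\cT^{X_n}\omega);\,X_n\in A_n\big]=\sum_{x\in A_n}g(n,x)F(\cT^x\omega)+O(n^{-\beta+\eps}).$$
There are $O(n^{2d})$ different sets $A_n$. So Lemma \ref{LmAver} with large $q$ and the Borel--Cantelli lemma allow us to replace $F(\cT^x\omega)$ by $\bE F=\bQ(\Phi)$, with a uniform error $O(n^{-\beta+2\eps})$. The remaining Riemann sum satisfies $\sum_{x\in A_n}g(n,x)=\mathfrak N(A)+O(n^{-1/2})$. Weak convergence follows because the continuous functions of finitely many $\omega_x$ contain a countable dense subset of $C(\Omega)$.
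\end{proof}

\section{Optimality of the exponents.}\label{ScOpt}

\begin{proof}[Proof of Theorem \ref{ThOpt}(a)]
Choose $\theta\in\mathbb R^d$ so that $\psi=\theta\cdot(\sum_e\omega_0(e)e-v)$ is not a.s. zero. Take $x=nv+\sqrt n\,\bD\theta+O(1)$ with $(n+1,x)\in\LL$. By Taylor's formula, uniformly in $\omega$,
$$\sum_e\omega_0(e)g(n,x-e)-g(n+1,x)=n^{-(d+1)/2}(c\psi+o(1)),\qquad c>0 .$$
Multiply this by $\rho(x)$. Since $p_{n+1}(0,x)=\sum_e\omega_0(e)p_n(e,x)$, the $L^1$ norm of the resulting left side is at most $\|R_{n+1}(x)\|_1+\sum_e\|R_n(x-e)\|_1$. On the other hand, $\bE[\rho(x)|\psi|]\to\bE|\psi|>0$ because $\bP$ is mixing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThOpt}(b)]
Let $\sigma_z=\omega_z(e_2)$ and $u_j(y)=\EXP_{\omega,y}X_j\cdot e_2$. Consider
$$V=\sum_x(x_2-nv_2)R_n(x)=u_n(0)-nv_2-\sum_x(x_2-nv_2)g(n,x)\rho(x),$$
where the sums are over $x$ with $(n,x)\in\LL$. We shall bound $\Cov(V,\sigma_z)$ from below for the sites $z$ with
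\begin{equation}\label{EqTube}
\delta n/2\le z_1\le\delta n,\qquad|z_2-z_1v_2/v_1|\le\sqrt{z_1}.
\end{equation}
Here $\delta<v_1/4$ is small, and $n$ is large depending on $\delta$.

Let $\omega'$ be $\omega$ with $\sigma_z$ replaced by an independent copy $\sigma'_z$, and let primes refer to $\omega'$. Telescoping the product of transition matrices gives
\begin{equation}\label{EqDuh}
u_n(0)-u_n'(0)=(\sigma_z-\sigma'_z)\sum_{t<n}p'_t(0,z)\big(u_{n-t-1}(z+e_2)-u_{n-t-1}(z-e_2)\big).
\end{equation}
Couple the walks from $z\pm e_2$ in the environment $\omega$ so that they make the same horizontal steps at the same times and stay together once they meet. Their vertical distance is even, so they never change order. Let $\cA_j$ be the event that the first coordinate exceeds $z_1$ at times $1,\dots,j$. Then
$$u_j(z+e_2)-u_j(z-e_2)\ge\EXP_{\omega,z+e_2}[X_j\cdot e_2;\cA_j]-\EXP_{\omega,z-e_2}[X_j\cdot e_2;\cA_j]\ge0 .$$
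The middle expression is independent of $\cF_{z_1}$. By translation invariance its mean is twice the probability of $\cA_j$, which is at least $2(a_+-a_-)$. Also $p'_t(0,z)\ge H(0,(t,z))$, and the latter is $\cF_{z_1-1}$-measurable. Multiply \eqref{EqDuh} by $(\sigma_z-\sigma_z')/2$ and take expectations. Using $\bar H=v_1g+O(W)$ we get
$$\Cov(u_n(0),\sigma_z)\ge c\sum_{t<n}\bar H(t,z)\ge c(\delta n)^{-1/2},$$
with $c$ independent of $\delta$.

For $x_1\ge v_1n/2$, formula \eqref{EqRho} with $k=z_1$, Lemma \ref{LmLayer}(b) and \eqref{EqSum1} give
$$|\Cov(\rho(x),\sigma_z)|\le\|\Delta_z\rho(x)\|_2\le C/n .$$
For the other $x$ the weights $g(n,x)$ are exponentially small. Hence
$$\Cov(V,\sigma_z)\ge c(\delta n)^{-1/2}-Cn^{-1/2}\ge n^{-1/2}$$
if $\delta$ is fixed small enough. The number of sites in \eqref{EqTube} is of order $n^{3/2}$, and the $\sigma_z$ are independent. So Bessel's inequality gives $\|V\|_2\ge cn^{1/4}$. On the other hand, splitting the sum at $|x-nv|=n^{1/2+\eps/4}$ and using \eqref{EqTail}, we obtain
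$$\|V\|_2\le Cn^{3/2+3\eps/4}\sup_x\|R_n(x)\|_2+o(1).$$
The claim follows.
\end{proof}

\end{document}
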